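\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\intercal}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\MC}{\textsc{MaxCut}}
\newcommand{\fpras}{\mathsf{FPRAS}}
\newcommand{\fptas}{\mathsf{FPTAS}}

\title{A Short Proof of Inapproximability for\\ Antiferromagnetic Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Galanis, \v{S}tefankovi\v{c} and Vigoda proved that, unless NP=RP, the partition function of an antiferromagnetic spin system cannot be approximated on triangle-free $\Delta$-regular graphs, even within an exponential factor, when its dominant phases are unbalanced, Hessian dominant and permutation symmetric. Their proof uses sharp asymptotics of two moments and small subgraph conditioning. Its application to $k$-colorings also uses a classification of the dominant phases, which they obtained for even $k$.

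We give a short proof that needs none of these. The reduction requires only that one good gadget exists, and we find it by averaging over graphs weighted by the square of their partition function. The average is controlled by Stirling's formula, the chain rule for entropy and one edge switching.

The argument does not use the Hessian and symmetry hypotheses. It therefore gives inapproximability for $k$-colorings for all $3\le k<\Delta$, and for the $q$-state Potts model for all $B<(\Delta-q)/\Delta$, whether the number of colors is even or odd.
\end{abstract}

\section{Introduction}

\subsection{Background}

A $q$-spin system is given by a symmetric $q\times q$ matrix $\B$ with non-negative entries. On a graph $G=(V,E)$, a configuration $\sigma:V\to[q]$ has weight
\[
w_G(\sigma)=\prod_{uv\in E}B_{\sigma(u)\sigma(v)}.
\]
The partition function is $Z_G=\sum_\sigma w_G(\sigma)$, and the Gibbs distribution is $\mu_G=w_G/Z_G$. The antiferromagnetic Potts model has a parameter $B\in[0,1)$ on the diagonal of $\B$ and ones elsewhere. When $B=0$, its partition function counts proper $q$-colorings.

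For antiferromagnetic 2-spin systems, the complexity of approximating $Z_G$ on $\Delta$-regular graphs changes at the uniqueness threshold of the infinite $\Delta$-regular tree. There is an $\fptas$ in the interior of the uniqueness region \cite{Weitz,SST,LLY}, and there is no $\fpras$ in the non-uniqueness region unless NP=RP \cite{Sly,SS,GSV16}.

Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} extended the hardness side to systems with more spins. Like \cite{MWW,Sly}, they analyze a random regular bipartite graph by the second moment method. They determine the limiting distribution of its partition function in each phase, which takes Hessian determinant computations and small subgraph conditioning. For colorings and the Potts model they verify the hypotheses of their theorem by solving a delicate optimization problem, and here they need an even number of colors. As far as we know, theirs is the only proof of these results, and recent work still quotes them with the parity restriction \cite{GZ,WXY}.

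\subsection{Main Results}

We reprove the three inapproximability theorems of \cite{GSV}, each under weaker hypotheses. Throughout, the model and $\Delta$ are fixed. We say that $Z_G$ is \emph{exponentially hard to approximate} if there is $\eps>0$ such that, unless NP=RP, no randomized polynomial-time algorithm approximates $Z_G$ within a factor $2^{\eps n}$ on $n$-vertex triangle-free $\Delta$-regular graphs. In particular, this excludes an $\fpras$.\footnote{The constant $\eps$ depends on $\B$ and $\Delta$. It is written $\eps(q,\Delta)$ in \cite{GSV}, but it depends on the fixed matrix there as well. In general it has to: for the Ising model near the threshold, changing $B$ by $\delta$ changes $\ln Z_G$ by $O(\delta n)$, and there is an $\fptas$ on the other side of the threshold.}

\subsubsection{Results for Colorings}

\begin{theorem}\label{thm:colorings}
For all $3\le k<\Delta$, the number of proper $k$-colorings is exponentially hard to approximate.
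\end{theorem}

For even $k$ this is \cite[Theorem 1.1]{GSV}.

\subsubsection{Results for Antiferromagnetic Potts}

\begin{theorem}\label{thm:Potts}
For all $q,\Delta\ge3$ and $0\le B<\frac{\Delta-q}{\Delta}$, the partition function of the $q$-state Potts model is exponentially hard to approximate.
\end{theorem}

For even $q$ this is \cite[Theorem 1.2]{GSV}. Wu, Xu and Yang \cite{WXY} recently determined the uniqueness threshold of the model. By their result, Theorem~\ref{thm:Potts} covers the whole non-uniqueness region except for the point $q=\Delta$, $B=0$.

\subsubsection{Results for General Antiferromagnetic Models}

The following notions are those of \cite{GSV}.

\begin{definition}
The matrix $\B$ is \emph{ergodic} if it is irreducible and aperiodic. It is \emph{antiferromagnetic} if it has one positive eigenvalue and $q-1$ negative eigenvalues.
\end{definition}

Let $H$ denote entropy, and put $p=\Delta/(\Delta-1)$. For a non-negative matrix $\A$ and a probability distribution $\rho$ on pairs of indices, with marginals $\alpha$ and $\beta$, let
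\begin{equation}\label{eq:psi}
\psi_{\A}(\rho)=H(\rho)+\sum_{i,j}\rho_{ij}\ln A_{ij}-\frac{H(\alpha)+H(\beta)}{p},
\end{equation}
where $0\ln0=0$. Define $\Psi_1(\alpha,\beta)=\Delta\max_\rho\psi_{\B}(\rho)$, the maximum being over $\rho$ with marginals $\alpha,\beta$. This is the function $\Psi_1$ of \cite[Section 2]{GSV}. It is the exponential growth rate of the expected weight of the configurations with spin frequencies $\alpha$ and $\beta$ on the two sides of a random $\Delta$-regular bipartite graph. Its maximizers $(\alpha,\beta)$ are the \emph{dominant phases}.

\begin{theorem}\label{thm:general}
Let $q\ge2$ and $\Delta\ge3$, and let $\B$ be ergodic and antiferromagnetic. If every dominant phase has $\alpha\ne\beta$, then $Z_G$ is exponentially hard to approximate.
\end{theorem}

The general theorem of \cite{GSV} has two further hypotheses. It asks that $\Psi_1$ have a negative definite Hessian at every dominant phase, and that all dominant phases be equivalent under automorphisms of $\B$ and the exchange of $\alpha$ with $\beta$. Without these hypotheses, the application to the Potts model no longer requires finding the dominant phases. It is enough to rule out $\alpha=\beta$.

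\begin{lemma}\label{lem:Potts}
For $q\ge3$ and $0\le B<\frac{\Delta-q}{\Delta}$, every dominant phase of the Potts model has $\alpha\neq\beta$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:colorings} and~\ref{thm:Potts}]
For $q\ge3$ the Potts matrix is ergodic. Its eigenvalues are $q-1+B>0$ and, with multiplicity $q-1$, $B-1<0$. Apply Theorem~\ref{thm:general} and Lemma~\ref{lem:Potts}. Colorings are the case $B=0$.
\end{proof}

\subsection{Proof Approach}

As in \cite{Sly,SS,GSV}, we reduce from \MC{} using bipartite gadgets of constant size. A gadget has a few terminals, whose spins should be nearly independent once the phase of the gadget is given.

The main simplification is in proving that such a gadget exists. We do not study a typical random graph. We choose the graph with probability proportional to $Z_G^2$, together with two Gibbs samples. Probabilities in this space are ratios of first moments, so nothing has to be proved about the concentration of $Z_G$. An estimate with error $e^{o(n)}$ locates the empirical distribution of the edges. A switching transfers this information to the terminals, and expanding a square then produces one good graph.

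We give up control over the probabilities of the individual phases, and some phases may disappear. The reduction only needs the surviving set to be closed under exchanging the two sides. This holds because our gadgets come from bipartite double covers. We obtain no explicit value of $\eps$, and we do not recover the results of \cite{GSV} on typical random graphs or their description of the dominant phases.

Several ideas are borrowed. From \cite{GSV} come the description of dominant phases by a matrix norm, the view of two samples as one configuration of a tensor power, and the phase labeling problem. Lemma~\ref{lem:convex} and the use of two overlapping cliques in Section~\ref{sec:maxcut} are also theirs. We allow real weights on the cliques, which removes their Diophantine approximation and their further layers of gadgets. Double covers with a few deleted edges are the gadgets of Sly and Sun \cite{SS}, whose analysis is specific to two spins.

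For tensor powers, \cite{GSV} use a norm inequality of Bennett \cite{Bennett}. We use the chain rule argument that is standard for hypercontractivity, see \cite{CC,LCCV}. The first moment over lifts of a graph goes back to Vontobel \cite{Vontobel}. Weighting a graph by its partition function is the planting method \cite{AC}, comparing two samples to detect independence is common in spin glass theory \cite{BC}, and switchings are a classical tool for regular graphs \cite{Wormald}.

Everything we need is proved below, apart from textbook facts and the hardness of \MC{} stated in Theorem~\ref{thm:maxcut}.

\subsection{Paper Outline}

Section~\ref{sec:phases} describes the dominant phases of $\B$ and of its tensor powers. Section~\ref{sec:reduction} proves Theorem~\ref{thm:general}, assuming the existence of the gadgets. The gadgets are constructed in Section~\ref{sec:gadget}, and Lemma~\ref{lem:Potts} is proved in Section~\ref{sec:Potts}.

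\section{Dominant Phases and Tensor Powers}\label{sec:phases}

From now on $\B$ is ergodic and antiferromagnetic. In particular, it is invertible. We also have that
\begin{equation}\label{eq:common}
\text{for all spins $i,j$ there is a spin $l$ with $B_{il}B_{jl}>0$.}
\end{equation}
Indeed, $\B$ is negative definite on a hyperplane, so no $2\times2$ principal submatrix of $\B$ is positive semidefinite. Hence all off-diagonal entries are positive. This gives \eqref{eq:common} for $q\ge3$. For $q=2$, aperiodicity gives an $l$ with $B_{ll}>0$, and this $l$ works.

\subsection{Dominant Phases as Maximizers of a Bilinear Form}

Powers of vectors are taken entrywise. Let
\[
\Lambda=\max\{x^\T\B y:\ x,y\ge0,\ \|x\|_p=\|y\|_p=1\}.
\]
Dividing $\B$ by $\Lambda$ preserves the dominant phases and shifts $\ln Z_G$ by a constant multiple of the number of vertices. We therefore assume $\Lambda=1$. Let $\Qc$ be the set of vectors $x$ that occur in a maximizing pair $(x,y)$. We call its elements \emph{phases}.

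\begin{lemma}\label{lem:phases}
\leavevmode
\begin{enumerate}
\item Each $x\in\Qc$ belongs to exactly one maximizing pair $(x,\bar x)$. The map $x\mapsto\bar x$ is an involution of $\Qc$, all entries of $x$ are positive, and $\bar x=(\B x)^{\Delta-1}$.
\item We have $\psi_{\B}\le0$, with equality exactly at the distributions $\rho^x_{ij}=x_iB_{ij}\bar x_j$ for $x\in\Qc$. The marginals of $\rho^x$ are $x^p$ and $\bar x^p$, so the dominant phases are the pairs $(x^p,\bar x^p)$.
\item The set $\Qc$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
By H\"older's inequality, for $x\in\Qc$ the maximum over $y$ is $\|\B x\|_\Delta=1$, and it is attained only at $y=(\B x)^{\Delta-1}$. Since $\B$ is symmetric, also $x=(\B\bar x)^{\Delta-1}$. Thus $x$ has the same support as $\B^2x$, which is positive by \eqref{eq:common}. This proves Item 1.

Let $\rho$ have marginals $\alpha,\beta$, and put $x=\alpha^{1/p}$ and $y=\beta^{1/p}$. These are unit vectors, and Jensen's inequality gives
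\[
\psi_{\B}(\rho)=\sum_{i,j}\rho_{ij}\ln\frac{x_iB_{ij}y_j}{\rho_{ij}}\le\ln (x^\T\B y)\le0.
\]
Equality forces $x\in\Qc$, $y=\bar x$ and $\rho=\rho^x$. Conversely, Item 1 shows that $\rho^x$ has marginals $x^p$ and $\bar x^p$, so $\psi_{\B}(\rho^x)=0$. This proves Item 2.

For Item 3, let $d=\Delta-1\ge2$. The vectors $u=x^{1/d}$ and $v=\bar x^{1/d}$ satisfy
\[
u^d=\B^{-1}v,\qquad v^d=\B^{-1}u.
\]
On the solution set of this system, the $d$-th power of any of the $2q$ variables can be replaced by a linear form, which lowers the total degree. So the polynomial functions on this set are spanned by the $d^{2q}$ monomials with all exponents below $d$. Polynomials can take arbitrary values on any finite set of points. Hence there are at most $d^{2q}$ solutions.
\end{proof}

The hypothesis of Theorem~\ref{thm:general} now says that $\bar x\ne x$ for every $x\in\Qc$.

\subsection{Tensor Powers}

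\begin{lemma}\label{lem:tensor}
Let $\rho$ be the law of a pair $(X,Y)$ in $[q]^m\times[q]^m$. Then $\psi_{\B^{\otimes m}}(\rho)\le0$. Equality holds if and only if the pairs $(X_t,Y_t)$ are independent and each has law $\rho^{x_t}$ for some $x_t\in\Qc$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being Lemma~\ref{lem:phases}. Write $X=(X_1,X')$ and $Y=(Y_1,Y')$. Let $\rho_1$ be the law of $(X_1,Y_1)$, and let $\rho'_{ij}$ be the law of $(X',Y')$ given $(X_1,Y_1)=(i,j)$. Writing $I$ for mutual information, the chain rule gives
\[
\psi_{\B^{\otimes m}}(\rho)=\psi_{\B}(\rho_1)+\sum_{i,j}\rho_1(i,j)\,\psi_{\B^{\otimes(m-1)}}(\rho'_{ij})-\frac{I(X';Y_1\mid X_1)+I(Y';X_1\mid Y_1)}{p}.
\]
Every term is non-positive, and all vanish for the product laws in the statement.

Suppose that all terms vanish. Then $\rho_1=\rho^{x_1}$ has the same support as $\B$. For $(i,j)$ in this support, $\rho'_{ij}$ is a product of laws $\rho^x$, so it is determined by its $X'$-marginal and also by its $Y'$-marginal. As the mutual informations vanish, the first of these marginals depends only on $i$ and the second only on $j$. Given $(i,j)$ and $(i',j')$ in the support, choose $l$ with $B_{il}B_{i'l}>0$. Then $\rho'_{ij}=\rho'_{il}=\rho'_{i'l}=\rho'_{i'j'}$. So $(X',Y')$ is independent of $(X_1,Y_1)$.
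\end{proof}

\section{General Reduction}\label{sec:reduction}

\subsection{Gadgets and the Phase Labeling Problem}

An \emph{$r$-gadget} is a simple bipartite graph, with sides $+$ and $-$, that has the following properties. It has $2r$ \emph{terminals} of degree $\Delta-1$, grouped into \emph{ports} $(v_t^+,v_t^-)$ for $t\in[r]$, where $v_t^{\pm}$ lies on side $\pm$. All other vertices have degree $\Delta$. Any two terminals are at distance at least $3$.

For an assignment $\eta$ of spins to the terminals, let $Z_G(\eta)$ be the total weight of the configurations that extend $\eta$. For $x\in\Qc$, let
\[
\Pi_x(\eta)=\prod_{t}x_{\eta(v_t^+)}\,\bar x_{\eta(v_t^-)}.
\]
The next lemma is proved in Section~\ref{sec:gadget}. What matters is that $\Qc_0$ and $C$ do not depend on $r$.

\begin{lemma}\label{lem:gadget}
There are a non-empty set $\Qc_0\subseteq\Qc$, closed under $x\mapsto\bar x$, and a constant $C$ with the following property. For every $r\ge1$ there are an $r$-gadget $G_r$ and a number $\gamma_r>0$ such that, for all $\eta$,
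\[
C^{-1}\gamma_r\sum_{x\in\Qc_0}\Pi_x(\eta)\ \le\ Z_{G_r}(\eta)\ \le\ C\gamma_r\sum_{x\in\Qc_0}\Pi_x(\eta).
\]
\end{lemma}

For $x,y\in\Qc$, define
\[
c(x,y)=-\ln(x^\T\B y)-\ln(\bar x^\T\B\bar y).
\]
By Lemma~\ref{lem:phases}, this is finite and non-negative, and
\begin{equation}\label{eq:cost}
c(x,y)=0\iff y=\bar x,\qquad\qquad c(x,y)=c(y,x)=c(\bar x,\bar y).
\end{equation}

An instance $\Ic$ of the \emph{phase labeling problem} consists of a set $U$ of variables and a list of \emph{links}. A link has endpoints $u,v\in U$, possibly equal, and a real weight $w>0$. It is either \emph{parallel} or \emph{crossed}. Under a labeling $(x_u)\in\Qc_0^U$, a parallel link costs $w\,c(x_u,x_v)$ and a crossed link costs $w\,c(x_u,\bar x_v)$. Let $\opt(\Ic)$ be the minimum total cost. Let $r(u)$ be the total weight of the links at $u$, with loops counted twice.

The following two lemmas are proved in Sections~\ref{sec:maxcut} and~\ref{sec:partition}.

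\begin{lemma}\label{lem:maxcut}
In the setting of Theorem~\ref{thm:general}, there are constants $\kappa>0$ and $\kappa'$ such that the following holds. Given a graph $\Gamma$ with $m$ edges and all degrees in $\{1,2,3\}$, one can construct in polynomial time an instance $\Ic$ with
\[
\opt(\Ic)=\kappa' m-\kappa\,\MC(\Gamma).
\]
It has $O(m)$ variables, each in at least one and at most $O(1)$ links, and its weights come from a fixed finite set.
\end{lemma}

\begin{lemma}\label{lem:partition}
Let $\Ic$ have integer weights, with $r(u)\ge1$ for all $u$. Take a copy of $G_{r(u)}$ for each $u\in U$. One can add edges to these copies, in polynomial time, to obtain a simple triangle-free $\Delta$-regular graph $G$ with
\[
\Big|\ln Z_G-\sum_{u\in U}\ln\gamma_{r(u)}+\opt(\Ic)\Big|\le|U|\ln(C|\Qc_0|).
\]
\end{lemma}

We combine them with a standard consequence of the PCP theorem.

\begin{theorem}[\cite{AK,BK}]\label{thm:maxcut}
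There is $\delta>0$ such that it is NP-hard to estimate $\MC(\Gamma)$ within an additive error $\delta|E(\Gamma)|$ on graphs $\Gamma$ of maximum degree $3$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Given $\Gamma$, discard its isolated vertices and form the instance $\Ic$ of Lemma~\ref{lem:maxcut}. For a large integer $M$, replace each weight $w$ by $\lceil Mw\rceil$. The new optimum is $M\opt(\Ic)+O(m)$. Applying Lemma~\ref{lem:partition} to the new instance gives a graph $G$ with
\[
\ln Z_G=\sum_u\ln\gamma_{r(u)}-M\kappa' m+M\kappa\,\MC(\Gamma)+O(m),
\]
where the implied constant does not depend on $M$. Fix $M$ so that the error term is at most $\delta M\kappa m/3$ in absolute value.

Now only finitely many gadgets and real constants occur. We build the gadgets and the integer weights into the algorithm, along with rational approximations of the constants. The graph $G$ has $n=O(m)$ vertices. So for small enough $\eps>0$, an approximation of $Z_G$ within a factor $2^{\eps n}$ determines $\MC(\Gamma)$ within $\delta m$. A randomized algorithm for this task would give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence NP=RP.
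\end{proof}

\subsection{A Property of Antiferromagnetic Spin Systems}

For a real-valued measure $\omega$ on $\Qc$, let
\[
\Ec(\omega)=-\sum_{x,y\in\Qc}\omega(x)\,\omega(y)\ln(x^\T\B y).
\]
The following lemma and its proof are essentially from \cite[Section 6.2]{GSV}.

\begin{lemma}\label{lem:convex}
The function $\Ec$ is strictly convex on the measures of any fixed total mass.
\end{lemma}

\begin{proof}
As $\Ec$ is a quadratic form, we must show that $\Ec(\omega)>0$ for every $\omega\ne0$ of total mass zero. By the spectral and Perron--Frobenius theorems, $\B=gg^\T-\Pb^\T\Pb$ for a positive vector $g$ and a matrix $\Pb$. Put $\phi_x=\Pb x/(g^\T x)$, so that
\[
x^\T\B y=(g^\T x)(g^\T y)\big(1-\langle\phi_x,\phi_y\rangle\big).
\]
Since $x^\T\B x>0$, we have $\|\phi_x\|_2<1$. The points $\phi_x$ are distinct. Indeed, if $\phi_x=\phi_y$, then $x/(g^\T x)-y/(g^\T y)$ lies in the kernel of $\B$, so the unit vectors $x$ and $y$ are equal.

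The terms $\ln(g^\T x)$ and $\ln(g^\T y)$ cancel in $\Ec(\omega)$, because $\omega$ has mass zero. Expanding the remaining logarithm gives
\[
\Ec(\omega)=\sum_{j\ge1}\frac1j\Big\|\sum_x\omega(x)\,\phi_x^{\otimes j}\Big\|_2^2\ge0.
\]
If this is zero, then $\sum_x\omega(x)P(\phi_x)=0$ for every polynomial $P$. Choosing $P$ to vanish at all the points but one shows that $\omega=0$.
\end{proof}

\subsection{From \MC{} to Phase Labeling}\label{sec:maxcut}

\begin{proof}[Proof of Lemma~\ref{lem:maxcut}]
Consider the non-negative measures $\omega$ on $\Qc_0$ that have total mass $2$ and satisfy $\omega(x)=\omega(\bar x)$ for all $x$. By Lemma~\ref{lem:convex}, $\Ec$ has a unique minimizer $\omega^*$ among them. Write
\[
\omega^*=\sum_{i=1}^{\ell}t_i\big(\delta_{y_i^*}+\delta_{\bar y_i^*}\big),\qquad t_i>0,
\]
where $\delta_y$ is the unit mass at $y$. For $y_1,\dots,y_\ell\in\Qc_0$, define
\begin{align*}
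D(y_1,\dots,y_\ell)&=\Ec\Big(\sum_it_i(\delta_{y_i}+\delta_{\bar y_i})\Big)-\Ec(\omega^*)\\
&=\sum_{i,j}t_it_j\big(c(y_i,y_j)+c(y_i,\bar y_j)\big)-\Ec(\omega^*).
\end{align*}
By the second line, $D$ is, up to a constant, the cost of a set of links on $\ell$ variables. By the first line, $D$ has minimum $0$ and does not change when $y_1$ is replaced by $\bar y_1$. Moreover, for $\mathbf y=(y_2,\dots,y_\ell)$, the uniqueness of $\omega^*$ gives
\begin{equation}\label{eq:rigid}
D(x,\mathbf y)=D(x',\mathbf y)=0\quad\Longrightarrow\quad x'\in\{x,\bar x\}.
\end{equation}

Among all $(x,\mathbf y)$ with $D(x,\mathbf y)=0$, choose one, $(x^\circ,\mathbf y^\circ)$, that minimizes $c(x,x)$. Let $\kappa=c(x^\circ,x^\circ)$. This is positive by \eqref{eq:cost}, because no phase satisfies $\bar x=x$. Choose $\lambda>0$ so that every non-zero value of $\lambda D$ is at least $\kappa$.

The instance $\Ic$ has one variable for each vertex of $\Gamma$. For each edge $uv$ it has $\ell-1$ further variables, with labels $\mathbf y$, and links whose total cost is $2\lambda\Ec(\omega^*)$ plus
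\begin{equation}\label{eq:edge}
\lambda D(x_u,\mathbf y)+\lambda D(x_v,\mathbf y)+c(x_u,x_v).
\end{equation}

The quantity \eqref{eq:edge} is non-negative, and it is at least $\kappa$ unless $x_v=\bar x_u$. This is clear if one of the first two terms is non-zero. If both are zero and $x_v\ne\bar x_u$, then $x_v=x_u$ by \eqref{eq:rigid}, and $c(x_u,x_u)\ge\kappa$ by the choice of $\kappa$.

Now call one phase in each pair $\{x,\bar x\}$ positive and the other negative. A labeling then defines a cut of $\Gamma$, and every uncut edge has $x_v\ne\bar x_u$. So the sum of \eqref{eq:edge} over all edges is at least $\kappa\,(m-\MC(\Gamma))$. Equality is attained by labeling the two sides of a maximum cut with $x^\circ$ and $\bar x^\circ$, and using $\mathbf y^\circ$ on every edge. The lemma follows with $\kappa'=\kappa+2\lambda\Ec(\omega^*)$.
\end{proof}

\subsection{From Phase Labeling to the Partition Function}\label{sec:partition}

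\begin{proof}[Proof of Lemma~\ref{lem:partition}]
Split each link of weight $w$ into $w$ links of weight one. For each of these, with endpoints $u$ and $v$, take an unused port $(a^+,a^-)$ in the gadget of $u$ and another unused port $(b^+,b^-)$ in the gadget of $v$. Add the edges $a^+b^+$ and $a^-b^-$ if the link is parallel. Add $a^+b^-$ and $a^-b^+$ if it is crossed.

The new edges form a perfect matching of the terminals, so $G$ is $\Delta$-regular. It is simple because no two terminals were adjacent. A triangle would contain at least one new edge, since the gadgets are bipartite, and at most one, since the new edges form a matching. Its other two edges would put two terminals of one gadget at distance $2$. So $G$ is triangle-free.

To compute $Z_G$, sum over the spins of all terminals, and replace each factor $Z_{G_{r(u)}}(\eta_u)$ by $\gamma_{r(u)}\sum_{x_u\in\Qc_0}\Pi_{x_u}(\eta_u)$. By Lemma~\ref{lem:gadget}, this changes the result by a factor of at most $C^{|U|}$ in either direction. For a fixed labeling $(x_u)$, the sum over the terminal spins factors over the new edges. A parallel link contributes
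\[
(x_u^\T\B x_v)(\bar x_u^\T\B\bar x_v)=e^{-c(x_u,x_v)},
\]
and a crossed link contributes $e^{-c(x_u,\bar x_v)}$. The sum of these products over all labelings lies between $e^{-\opt(\Ic)}$ and $|\Qc_0|^{|U|}e^{-\opt(\Ic)}$.
\end{proof}

\section{Construction of the Gadgets}\label{sec:gadget}

In this section we prove Lemma~\ref{lem:gadget}. Until the last step $r$ is fixed, and $o(\cdot)$ refers to $n\to\infty$.

\subsection{A Random Graph with Two Configurations}

Take disjoint sets $V_0,\dots,V_\Delta$ of size $n>r$. For every ordered pair $u\ne v$ in $\{0,\dots,\Delta\}$, take a bijection $f_{uv}:[n]\to V_u$, and write $f=(f_{uv})$. Let $F$ be the graph with the edges
\[
f_{uv}(t)\,f_{vu}(t)\qquad(u<v,\ t\in[n]),
\]
omitting those with $(u,v)=(0,1)$ and $t\le r$. Thus $F$ is a lift of the complete graph $K_{\Delta+1}$ with $r$ edges deleted. The $2r$ endpoints of the deleted edges are its terminals.

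Let $G$ be the bipartite double cover of $F$. It has vertices $w^+$ and $w^-$ for each vertex $w$ of $F$, and edges $w_1^+w_2^-$ and $w_1^-w_2^+$ for each edge $w_1w_2$ of $F$. Each terminal $w$ of $F$ gives a port $(w^+,w^-)$ of $G$. We define $Z_G(\eta)$ and $\Pi_x(\eta)$ for these $2r$ ports as before. Let $\nu_x$ be the product distribution proportional to $\Pi_x$.

Choose $(f,\sigma,\tau)$ at random, where $\sigma$ and $\tau$ are configurations on $G$, with probability proportional to $w_G(\sigma)w_G(\tau)$. Given $f$, the configurations are independent samples from $\mu_G$. All probabilities and expectations below refer to this space.

We encode $(\sigma,\tau)$ as one configuration $s$ on $F$, with spins in $[q]^4$:
\[
s(w)=\big(\sigma(w^+),\sigma(w^-),\tau(w^+),\tau(w^-)\big).
\]
Then $w_G(\sigma)w_G(\tau)$ is the weight of $s$ for the symmetric interaction matrix
\[
A_{ab}=B_{a_1b_2}B_{a_2b_1}B_{a_3b_4}B_{a_4b_3}.
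\]
This is $\B^{\otimes4}$ with its columns permuted. So it inherits \eqref{eq:common}, and Lemma~\ref{lem:tensor} applies to $\psi_{\A}$ with the coordinates paired as in this product. For $x,y\in\Qc$, put
\[
z^{xy}=x\otimes\bar x\otimes y\otimes\bar y,\qquad\qquad\rho^{xy}_{ab}=z^{xy}_aA_{ab}\,z^{xy}_b.
\]
The distribution $\rho^{xy}$ is symmetric. It is the product of $\rho^x,\rho^{\bar x},\rho^y,\rho^{\bar y}$, so $\psi_{\A}(\rho^{xy})=0$.

To avoid divisibility questions, fix some $x_0\in\Qc$ and let $n$ tend to infinity through the values $\sum_{a,b}\lfloor L\rho^{x_0x_0}_{ab}\rfloor$ with $L\in\mathbb N$.

The \emph{phase} of a configuration on $G$ is the $x\in\Qc$ for which $x^p$ is nearest to its empirical spin distribution on $V_0^+=\{w^+:w\in V_0\}$. Ties are broken by a fixed rule. Let $E_{xy}$ be the event that $\sigma$ has phase $x$ and $\tau$ has phase $y$. This event depends only on $s$.

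\subsection{The Spins on the Edges}

For $u<v$, let $\rho_{uv}$ be the empirical distribution of the pairs of spins that $s$ puts on the edges of $F$ from $V_u$ to $V_v$.

\begin{lemma}\label{lem:edges}
For all $x,y\in\Qc$, we have $\E\big[\ones_{E_{xy}}\|\rho_{01}-\rho^{xy}\|_1\big]=o(1)$.
\end{lemma}

\begin{proof}
Let $\alpha_u$ be the empirical distribution of $s$ on $V_u$. The marginals of $\rho_{uv}$ are within $O(1/n)$ of $\alpha_u$ and $\alpha_v$. Call the family $(\alpha_u,\rho_{uv})$ the \emph{type} of $(f,s)$.

Fix a type of positive probability, and let $N_u=e^{nH(\alpha_u)+o(n)}$ be the number of sequences of length $n$ with empirical distribution $\alpha_u$. We count the pairs $(f,s)$ of this type. There are $\prod_uN_u$ choices for $s$. For each $u<v$, there are $e^{nH(\rho_{uv})+o(n)}$ choices for the two sequences $s\circ f_{uv}$ and $s\circ f_{vu}$; the deleted edges affect this only by a bounded factor. Each sequence $s\circ f_{uv}$ is realized by $n!/N_u$ bijections $f_{uv}$. Altogether $N_u$ appears with exponent $1-\Delta=-\Delta/p$, which we share equally among the $\Delta$ pairs containing $u$. Including the edge weights, the total weight of the type is
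\[
(n!)^{\Delta(\Delta+1)}\exp\Big(n\sum_{u<v}\psi_{\A}(\rho_{uv})+o(n)\Big),
\]
uniformly over the types.

For some type the sum in the exponent is $o(1)$. To see this, use the symmetric matrix of counts $\lfloor L\rho^{x_0x_0}_{ab}\rfloor$ between every two sets $V_u,V_v$, before the $r$ edges are deleted. There are only polynomially many types, and $\psi_{\A}\le0$. It follows that $\sum_{u<v}\psi_{\A}(\rho_{uv})\to0$ in probability.

The function $\psi_{\A}$ is continuous on the compact set of distributions supported on the positive entries of $\A$. Hence the type approaches, in probability, the set of families in which every $\rho_{uv}$ has marginals exactly $\alpha_u,\alpha_v$ and satisfies $\psi_{\A}(\rho_{uv})=0$.

Consider such a family. By Lemma~\ref{lem:tensor}, each $\rho_{uv}$ is a product of four laws of the form $\rho^x$. So $\alpha_u=(x_u\otimes x'_u\otimes y_u\otimes y'_u)^p$ for some phases satisfying $x'_v=\bar x_u$ and $y'_v=\bar y_u$ whenever $u\ne v$. There are at least three indices, so $x_u=x$ and $y_u=y$ do not depend on $u$. Therefore $\rho_{01}=\rho^{xy}$.

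We have shown that $\rho_{01}$ approaches the finite set $\{\rho^{xy}:x,y\in\Qc\}$ in probability. When it is close enough to $\rho^{xy}$ and $n$ is large, the phases of $\sigma$ and $\tau$ are $x$ and $y$. The lemma follows.
\end{proof}

\subsection{The Spins on the Terminals}

Let $E_{xy}(\eta,\eta')$ be the event that $E_{xy}$ holds, $\sigma$ equals $\eta$ on the terminals, and $\tau$ equals $\eta'$ on the terminals.

\begin{lemma}\label{lem:terminals}
For all $x,y,\eta,\eta'$, we have $\Pr[E_{xy}(\eta,\eta')]=\nu_x(\eta)\,\nu_y(\eta')\Pr[E_{xy}]+o(1)$.
\end{lemma}

\begin{proof}
Write $z=z^{xy}$. Encode $(\eta,\eta')$ as an assignment $\xi$ of spins in $[q]^4$ to the terminals of $F$, and write $E(\xi)$ for the corresponding event. Note that $\nu_x(\eta)\nu_y(\eta')$ is proportional to $\prod_wz_{\xi(w)}$, where $w$ runs over these terminals.

Let $\xi$ and $\xi'$ differ at just one terminal, where their spins are $a$ and $a'$. Say this terminal is $f_{01}(t)$; the case of $f_{10}(t)$ is symmetric. Choose $b$ with $A_{ab}A_{a'b}>0$.

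Take $(f,s)\in E(\xi)$ and an index $t'>r$ for which the edge $f_{01}(t')f_{10}(t')$ has spins $(a',b)$. Exchange the values $f_{01}(t)$ and $f_{01}(t')$, and leave $s$ unchanged. The result lies in $E(\xi')$, the edge with index $t'$ now has spins $(a,b)$, and the weight has been multiplied by $A_{ab}/A_{a'b}$. Repeating the exchange undoes it, so this is a bijection between the two kinds of triples $(f,s,t')$. Summing their weights gives
\[
A_{ab}\,\E\big[\ones_{E(\xi)}\,\rho_{01}(a',b)\big]=A_{a'b}\,\E\big[\ones_{E(\xi')}\,\rho_{01}(a,b)\big].
\]
By Lemma~\ref{lem:edges}, we may replace $\rho_{01}(a',b)$ by $z_{a'}A_{a'b}z_b$ and $\rho_{01}(a,b)$ by $z_aA_{ab}z_b$, with an error of $o(1)$. After cancelling positive constants, we get
\[
\Pr[E(\xi)]/z_a=\Pr[E(\xi')]/z_{a'}+o(1).
\]
Changing the terminals one at a time shows that $\Pr[E(\xi)]/\prod_wz_{\xi(w)}$ is the same for all $\xi$, up to $o(1)$. Since $\sum_\xi\Pr[E(\xi)]=\Pr[E_{xy}]$, the lemma follows.
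\end{proof}

\subsection{Proof of Lemma~\ref{lem:gadget}}

\paragraph{Choosing one graph.}
For a given $f$, let $m_x(\eta)$ be the probability under $\mu_G$ of having phase $x$ and terminal spins $\eta$. Let $m_x=\sum_\eta m_x(\eta)$. Given $f$, the configurations $\sigma$ and $\tau$ are independent, so Lemma~\ref{lem:terminals} with $y=x$ reads
\[
\E[m_x(\eta)\,m_x(\eta')]=\nu_x(\eta)\,\nu_x(\eta')\,\E[m_x^2]+o(1).
\]
Summing over $\eta'$ gives $\E[m_x(\eta)\,m_x]=\nu_x(\eta)\,\E[m_x^2]+o(1)$. Expanding the square, we obtain
\[
\E\Big[\sum_{x,\eta}\big(m_x(\eta)-\nu_x(\eta)\,m_x\big)^2\Big]=o(1).
\]
For each $n$, fix an $f$ for which the sum is at most its expectation. Pass to a subsequence along which each $m_x$ has a limit $m_x^\infty$. Along this sequence of graphs,
\begin{equation}\label{eq:limit}
Z_G(\eta)/Z_G\ \longrightarrow\ \sum_{x\in\Qc}m_x^\infty\,\nu_x(\eta)\qquad\text{for every }\eta.
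\end{equation}

\paragraph{Using the symmetry.}
The map $w^+\leftrightarrow w^-$ is an automorphism of $G$. It preserves the left side of \eqref{eq:limit} and exchanges $\nu_x$ with $\nu_{\bar x}$. So \eqref{eq:limit} remains true when $m_x^\infty$ is replaced by $(m_x^\infty+m_{\bar x}^\infty)/2$. Also, $\Pi_x$ and $\Pi_{\bar x}$ have the same normalizing constant. Hence positive multiples of the vectors $(Z_G(\eta))_\eta$ converge to $\sum_x\pi_x\Pi_x$, where $\pi$ is a probability vector on $\Qc$ with $\pi_x=\pi_{\bar x}$.

\paragraph{Joining terminals.}
Suppose that we add an edge between a $+$ terminal and a $-$ terminal and stop regarding them as terminals. This applies a fixed linear map to $(Z_G(\eta))_\eta$. The map sends $\Pi_x$ to $x^\T\B\bar x=1$ times the corresponding product over the remaining terminals. So the convergence above persists, with the same $\pi$.

Do this for the $r$ edges $f_{01}(t)^-f_{10}(t)^+$ with $t\le r$. The remaining terminals form the $r$ ports $(f_{01}(t)^+,f_{10}(t)^-)$, and the resulting graph is an $r$-gadget. Indeed, it is simple and bipartite with the right degrees. Every vertex has at most one neighbor in $V_0^+$ and at most one in $V_1^-$, so two terminals on the same side have no common neighbor. Two terminals on opposite sides are not adjacent, so they too are at distance at least $3$.

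\paragraph{Removing the dependence on $r$.}
Let $\Pc_r$ be the set of probability vectors $\pi$ with $\pi_x=\pi_{\bar x}$ such that $\sum_x\pi_x\Pi_x$ is a limit of positive multiples of vectors $(Z_G(\eta))_\eta$ of $r$-gadgets. This set is compact, and we have just shown that it is non-empty. Joining the two terminals of one port turns an $(r+1)$-gadget into an $r$-gadget, so $\Pc_{r+1}\subseteq\Pc_r$. Hence some $\pi$ lies in every $\Pc_r$.

Let $\Qc_0$ be the support of $\pi$. The numbers $\sum_x\pi_x\Pi_x(\eta)$ are all positive. So for each $r$ there are an $r$-gadget $G_r$ and $\gamma_r>0$ such that $Z_{G_r}(\eta)/\gamma_r$ is within a factor $2$ of $\sum_x\pi_x\Pi_x(\eta)$ for every $\eta$. The lemma holds with $C=2/\min_{x\in\Qc_0}\pi_x$.\qed

\section{The Potts Model and Colorings}\label{sec:Potts}

\begin{proof}[Proof of Lemma~\ref{lem:Potts}]
Here $\B$ denotes the Potts matrix before it is divided by $\Lambda$. Suppose that some $x\in\Qc$ has $\bar x=x$. By Lemma~\ref{lem:phases}, $\B x=\Lambda x^{1/(\Delta-1)}$, that is,
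\[
\Lambda x_i^{1/(\Delta-1)}+(1-B)\,x_i=\sum_jx_j\qquad\text{for all }i.
\]
The left side is strictly increasing in $x_i$, so $x$ is a constant vector. Thus the pair $(\ones,\ones)$ maximizes the ratio $y^\T\B y'/(\|y\|_p\|y'\|_p)$ over non-negative, non-zero $y,y'$.

Take $v$ with $\sum_iv_i=0$ and $\sum_iv_i^2=q$, and put $y=\ones+tv$ and $y'=\ones-tv$ for small $t>0$. Then
\[
y^\T\B y'=q(q-1+B)\Big(1+\frac{1-B}{q-1+B}\,t^2\Big),\qquad
\|y\|_p\|y'\|_p=q^{2/p}\Big(1+\frac{t^2}{\Delta-1}+O(t^3)\Big).
\]
The condition $B<\frac{\Delta-q}{\Delta}$ is equivalent to $\frac{1-B}{q-1+B}>\frac1{\Delta-1}$. So the ratio is larger for small $t>0$ than for $t=0$, a contradiction.
\end{proof}

\end{document}
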